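\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\newcommand{\Id}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ps}{\mathsf{s}}
\newcommand{\pa}{\mathsf{a}}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newenvironment{remark}{\begin{rem}\normalfont}{\end{rem}}

\title{The second class particle process\\ in three and more dimensions}
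\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We consider the asymmetric simple exclusion process on $\Z^d$, $d\geq 3$, with an arbitrary irreducible jump kernel of finite range, started from a Bernoulli measure of any density. We prove that a second class particle converges under diffusive scaling to a non-degenerate Brownian motion, for almost every initial configuration. So far only its law at a single time was understood. We also obtain Gaussian tails and a local limit theorem for the two-point function, and the decay $t^{-d/2}$ of variances. The proof needs no invariant measure for the process seen from the particle. It rests on a Nash inequality for the signed measure carried by a discrepancy.
\end{abstract}

\section{Introduction}
The asymmetric simple exclusion process (ASEP) on $\Z^d$ is the basic lattice model of a driven gas with one conserved quantity. A configuration is an element $\eta\in\{0,1\}^{\Z^d}$, with $\eta(x)=1$ if there is a particle at $x$. Each particle tries to jump by $z$ at rate $p(z)$, and the attempt is discarded if the target is occupied. We always assume that $p$ has finite range and that its support generates the group $\Z^d$.

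On local functions, the generator of the process $(\eta_t)_{t\geq0}$ is
\begin{equation}\label{eqGen}
\cL G(\eta)=\sum_{x,y}p(y-x)\eta(x)(1-\eta(y))\big(G(\eta^{xy})-G(\eta)\big),
\end{equation}
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ interchanged. For each $\rho\in(0,1)$ the Bernoulli product measure $\nu=\nu_\rho$ is invariant, see~\cite{Li85}. With $m=\sum_z zp(z)$, the density on the Euler scale is the entropy solution of
\begin{equation}
\partial_t\varrho+m\cdot\nabla\big(\varrho(1-\varrho)\big)=0,
\end{equation}
see~\cite{Re91}. At density $\rho$ the characteristics of this equation have velocity $v=(1-2\rho)m$.

The microscopic counterpart of a characteristic is the second class particle. Run two copies of the process with the same clocks, from configurations which differ only at the origin. At each later time they differ at exactly one site $X_t$. If the initial configuration has law $\nu$, then
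\begin{equation}\label{eqTwoPoint}
\Pb(X_t=x)=\chi^{-1}\Cov(\eta_t(x),\eta_0(0)),\qquad \chi=\rho(1-\rho).
\end{equation}
Thus the law of $X_t$ at one time is the two-point function of the gas. No such formula is available for the joint law at several times.

In one dimension much is known about the whole trajectory. At a shock between two Bernoulli densities it converges to a Brownian motion~\cite{FF94}. For the totally asymmetric process with a deterministic shock, the one-time limit law was found in~\cite{FGN19}. Ferrari and Nejjar~\cite{FN23} then determined the limit process, a difference of two Airy$_1$ processes, from an identity which expresses the joint laws of the particle through two height functions. In equilibrium the fluctuations of the nearest neighbor model have order $t^{2/3}$~\cite{BS10}, and in the totally asymmetric case the trajectory converges to a competition interface of the directed landscape~\cite{RV21}. These results depend on the order structure of $\Z$.

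For $d\geq3$ the gas is diffusive. Landim and Yau~\cite{LY97} proved the fluctuation-dissipation equation, and Chang, Landim and Olla~\cite{CLO01} showed that the equilibrium density fluctuations converge to an Ornstein--Uhlenbeck process, see also~\cite{LOV04}. Through \eqref{eqTwoPoint}, this gives a Gaussian limit for $X_t$ at a single time. For $d=2$ there are logarithmic corrections~\cite{Ya04}, and a one-time central limit theorem for the second class particle was recently obtained by Moulard~\cite{Mo26}. He points out that no scaling limit beyond one-time marginals is known in higher dimensions either~\cite[Remark~1.5]{Mo26}. For a tagged particle the invariance principle in $d\geq3$ was proven in~\cite{SVY00}, by an extension of the method of~\cite{KV86}. That method starts from an explicit invariant measure for the process seen from the particle. For a second class particle the Bernoulli measure does not have this property when $p$ is asymmetric, and no explicit substitute is known in $d\geq2$.

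In this paper we determine the limit process for all $d\geq3$. We show in Theorem~\ref{thmMain} that, for $\nu$-almost every initial configuration,
\begin{equation}
\Big(\frac{X_{Nt}-vNt}{\sqrt N}\Big)_{t\geq0}\Longrightarrow (B_t)_{t\geq0}\qquad\textrm{as }N\to\infty,
\end{equation}
where $B$ is a Brownian motion with a deterministic, positive definite covariance matrix $D$. There is no restriction on the density or on the size of the asymmetry. In Theorem~\ref{thmTwoPoint} we prove a Gaussian tail bound and a local limit theorem for \eqref{eqTwoPoint}, and we show that variances of local functions decay like $t^{-d/2}$.

As in~\cite{FN23}, we study the particle through the two configurations between which it is the discrepancy. In place of their height functions we use the difference of their laws. Given the initial configuration, the expectation of $\varphi(X_t)$ is a discrete derivative of the expectation of $\sum_y\varphi(y)\eta_t(y)$. We first show that the latter is close in $L^2(\nu)$ to a linear function of the initial configuration. An $L^2$ estimate can only describe a particle started at a typical site, whereas the site occupied by the particle at a later time is correlated with the gas. The main step, Theorem~\ref{thmSmooth}, removes this obstacle: it bounds the derivative at a site which may be chosen as an arbitrary function of the configuration.

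Several ingredients are classical. The expansion in the orthogonal basis of $L^2(\nu)$, and the role of transience in it, come from~\cite{LY97,SVY00}. The passage from a functional inequality to decay is due to Nash~\cite{Na58}; for symmetric conservative dynamics, variance decay was studied in~\cite{BZ99,JLQY99}. Conjugation by exponential weights is Davies' method~\cite{Da87}, and the gain obtained from a small power weight is akin to hole filling~\cite{Wi71}. What we believe to be new is the Nash inequality of Proposition~\ref{propNash}, and the use of weights which depend only on the extreme points of the sets indexing the basis. The results of~\cite{LY97,CLO01,LOV04} are not used.

Section~\ref{SectFinite} contains the finite-time estimate, Theorem~\ref{thmSmooth}. The large time results are stated and proven in Section~\ref{SectAsymptotics}. Appendix~\ref{AppInput} lists the known results that we take as input, and Appendix~\ref{AppMean} recalls the computation of the mean of $X_t$.

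\section{Dependence on the initial configuration}\label{SectFinite}
Here we fix the notation and prove the smoothing estimate on which the paper is based.

\subsection{The model}
Let $d\geq3$ and $\rho\in(0,1)$. We write $|\cdot|$ for the maximum norm and $x\sim y$ for nearest neighbors. The kernel $p$ is a probability on $\Z^d\setminus\{0\}$ which vanishes for $|z|>R$. Its symmetric and antisymmetric parts are $\ps$ and $\pa$. Unless stated otherwise, the constants $C,c>0$ depend only on $d,p,\rho$.

We attach to each ordered pair $(x,y)$ a Poisson clock of rate $p(y-x)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty. We write $\Pb_\eta$ when $\eta_0=\eta$, and $\Pb$ when $\eta_0$ has law $\nu$. The semigroup is $P_t$. Its adjoint $P_t^*$ in $L^2=L^2(\nu)$ is the semigroup for the kernel $p(-\,\cdot)$. The norm of $L^2$ is $\|\cdot\|$.

Let $\eta^{x,1}$ and $\eta^{x,0}$ be $\eta$ with the value at $x$ set to $1$ and to $0$. The processes started from $\eta_0^{x,1}$ and $\eta_0^{x,0}$ differ at time $t$ at a single site $X^x_t$, and one of them is $\eta_t$. This defines all the second class particles $X^x$ on one probability space. Each of them jumps from $y$ to $y+z$ at rate
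\begin{equation}\label{eqRates}
p(z)(1-\eta_t(y+z))+p(-z)\eta_t(y+z),
\end{equation}
so its total jump rate is at most $2$. We put
\[
X_t=X^0_t,\qquad \bar X^x_t=X^x_t-vt,\qquad \bar X_t=X_t-vt,\qquad q_t(x)=\Pb(X_t=x).
\]
With $\partial_xG(\eta)=\sqrt\chi\,(G(\eta^{x,1})-G(\eta^{x,0}))$, the definition of $X^x$ gives, for local $G$,
\begin{equation}\label{eqIdentity}
\partial_xP_tG(\eta)=\E_\eta\big[(\partial_{X^x_t}G)(\eta_t)\big].
\end{equation}

Let $\psi_x=(\eta(x)-\rho)/\sqrt\chi$ and $\Psi_A=\prod_{x\in A}\psi_x$ for finite $A\subset\Z^d$. These functions are an orthonormal basis of $L^2$. We identify $G=\sum_Ag(A)\Psi_A$ with its family of coefficients $g$, and we write $G^{\geq2}$ for the part of the sum with $|A|\geq2$. Then
\begin{equation}\label{eqDeriv}
\langle\psi_x,G\rangle=\nu(\partial_xG),\qquad \|\partial_xG\|^2=\sum_{A\ni x}g(A)^2 .
\end{equation}
For $\varphi\in\ell^1(\Z^d)$ let $Y(\varphi)=\sum_y\varphi(y)\psi_y$, so that $\|Y(\varphi)\|=\|\varphi\|_2$. By \eqref{eqIdentity},
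\begin{equation}\label{eqLinear}
\partial_xP_tY(\varphi)(\eta)=\E_\eta\varphi(X^x_t),\qquad \langle\psi_x,P_tY(\varphi)\rangle=\E\varphi(x+X_t).
\end{equation}
In particular $q_t(x)=\langle\psi_0,P_t\psi_x\rangle$, which is \eqref{eqTwoPoint}.

The isometry $T_{xy}G(\eta)=G(\eta^{xy})$ maps $\Psi_A$ to $\Psi_{A^{xy}}$, where $A^{xy}$ is the image of $A$ under the transposition of $x$ and $y$. The Dirichlet form is
\begin{equation}\label{eqDir}
\cD(G)=\frac14\sum_{x,y}\ps(y-x)\|T_{xy}G-G\|^2=\frac12\sum_A\sum_{x\in A,\,y\notin A}\ps(y-x)\big(g(A^{xy})-g(A)\big)^2 .
\end{equation}
By irreducibility, a transposition at bounded distance is a product of boundedly many transpositions along the support of $\ps$. Hence, for each $K$,
\begin{equation}\label{eqPath}
\sum_{|x-y|\leq K}\|T_{xy}G-G\|^2\leq C_K\cD(G).
\end{equation}
For all $G\in L^2$ we have the energy inequality (see Appendix~\ref{AppInput})
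\begin{equation}\label{eqEnergy}
\|P_tG\|^2+2\int_0^t\cD(P_sG)\,ds\leq\|G\|^2,
\end{equation}
and the same holds for $P_t^*$.

\subsection{A smoothing estimate}
In the following theorem the starting point of the second class particle may depend on the configuration in any way.

\begin{thm}\label{thmSmooth}
Let $Z\in\Z^d$ and $w\in[-1,1]$ be measurable functions of $\eta_0$. Let $L\geq1$ and $0<\tau\leq L^2$, and assume that
\begin{equation}\label{eqMoment}
\sup_{t\leq\tau}\E\big(1+|\bar X^Z_t|/L\big)^{d+5}\leq K .
\end{equation}
Then, for all $G\in L^2$,
\begin{equation}
\big|\E[w\,\partial_ZP_\tau G(\eta_0)]\big|\leq C_K\,L^{-d/2}\,(L^2/\tau)^{(d+1)/2}\,\|G\| .
\end{equation}
\end{thm}
\begin{proof}
For every $t$ the configuration $\eta_t$ has law $\nu$. By Proposition~\ref{propNash} below, for $t\leq\tau$ there is $\sigma_t\in L^2$ with
\[
\langle\sigma_t,G\rangle=\E\big[w\,(\partial_{X^Z_t}G)(\eta_t)\big].
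\]
By \eqref{eqIdentity}, $\sigma_t=P_t^*\sigma_0$. We have to bound $\|\sigma_\tau\|$. The function $y(t)=L^d\|\sigma_t\|^2$ is finite and non-increasing. Average \eqref{eqNash} over the times in $[t/2,t]$ and use \eqref{eqEnergy}. This gives, for all $\lambda\in(0,1]$,
\[
y(t)\leq C_1\Big(\frac{\lambda^2L^2}{t}\,y(t/2)+\lambda^{-2d-2}\Big),
\]
where $C_1\geq1$ depends on $K$. Take $\lambda^2=\e t/L^2$ with $\e=2^{-d-2}/C_1$. Then the finite number $y_*=\sup_{0<t\leq\tau}(t/L^2)^{d+1}y(t)$ satisfies $y_*\leq\frac12y_*+C_1\e^{-d-1}$. Thus $y(\tau)\leq C_K(L^2/\tau)^{d+1}$.
\end{proof}

The Nash inequality relies on the following form of Hardy's inequality. Its proof uses the observation of~\cite{HO77} that kinetic energy controls the gradient of the square root of the one-particle density.

\begin{lem}\label{lemHardy}
For all $G\in L^2$ and $z\in\R^d$,
\begin{equation}
\sum_x\frac{\|\partial_xG\|^2}{(1+|x-z|)^2}\leq C\cD(G).
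\end{equation}
\end{lem}
\begin{proof}
We have $\|\partial_xG\|=\|\partial_yT_{xy}G\|$, so by \eqref{eqDeriv}
\[
\big|\|\partial_xG\|-\|\partial_yG\|\big|\leq\|T_{xy}G-G\|.
\]
Also $\|\partial_xG\|\to0$ as $|x|\to\infty$, by \eqref{eqDeriv} and dominated convergence. Apply \eqref{eqHardyZ} to $x\mapsto\|\partial_xG\|$ and use \eqref{eqPath}.
\end{proof}

\begin{prop}\label{propNash}
Let $\eta$ have law $\nu$, and let $X\in\Z^d$ and $w\in[-1,1]$ be random variables on the same space, with arbitrary dependence. Assume that $\E(1+|X-z|/L)^{d+5}\leq K$ for some $z\in\R^d$ and $L\geq1$. Then there is $\sigma\in L^2$ with $\langle\sigma,G\rangle=\E[w\,\partial_XG(\eta)]$ for all $G\in L^2$, and for all $\lambda\in(0,1]$
\begin{equation}\label{eqNash}
L^d\|\sigma\|^2\leq C_K\big(\lambda^2L^{d+2}\cD(\sigma)+\lambda^{-2d-2}\big).
\end{equation}
\end{prop}
\begin{proof}
In this proof constants depend on $K$. Two applications of the Cauchy--Schwarz inequality give
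\[
\E|\partial_XG(\eta)|\leq\sum_x\Pb(X=x)^{1/2}\|\partial_xG\|\leq CL^{d/2}\|G\| .
\]
So $\sigma$ exists and $L^d\|\sigma\|^2\leq CL^{2d}$. This proves \eqref{eqNash} for $\lambda<1/L$.

For $\lambda\geq1/L$, partition $\Z^d$ into cubes $Q$ of side $\ell=\lfloor\lambda L\rfloor$. Let $\Pi_Q$ be the average over all permutations of the sites of $Q$. These are commuting orthogonal projections, and we denote their product by $\Pi$. By \eqref{eqGap} and \eqref{eqPath},
\begin{equation}\label{eqHigh}
\|G-\Pi G\|^2\leq\sum_Q\|G-\Pi_QG\|^2\leq C\ell^2\cD(G).
\end{equation}
Moreover, $\Pi$ commutes with the multiplication of $g(A)$ by $|A\cap Q|$. By \eqref{eqDeriv},
\begin{equation}\label{eqNumber}
\sum_{x\in Q}\|\partial_x\Pi G\|^2\leq\sum_{x\in Q}\|\partial_xG\|^2 .
\end{equation}

The key point is that $\partial_x\Pi G(\eta)=\partial_y\Pi G(\eta)$ whenever $x,y\in Q$ and $\eta(x)=\eta(y)$. Let $n_Q$ be the smaller of the numbers of particles and of holes in $Q$, replaced by $1$ if it is zero. On the event $\{X\in Q\}$ we then have
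\[
(\partial_X\Pi G)^2\leq n_Q^{-1}\sum_{x\in Q}(\partial_x\Pi G)^2,
\]
however $X$ was chosen. The number of particles in $Q$ is binomial, so $\E n_Q^{-2}\leq C\ell^{-2d}$. H\"older's inequality with exponents $4,4,2$ and \eqref{eqNumber} give
\[
\E\big[\Id_{X\in Q}|\partial_X\Pi G|\big]\leq C\ell^{-d/2}\,\Pb(X\in Q)^{1/4}\Big(\sum_{x\in Q}\|\partial_xG\|^2\Big)^{1/2}.
\]
Put $r_Q=1+\dist(Q,z)/L$. By Lemma~\ref{lemHardy}, $\sum_Qr_Q^{-2}\sum_{x\in Q}\|\partial_xG\|^2\leq CL^2\cD(G)$. By the moment assumption,
\[
\sum_Qr_Q^2\,\Pb(X\in Q)^{1/2}\leq\Big(\sum_Qr_Q^{d+5}\Pb(X\in Q)\Big)^{1/2}\Big(\sum_Qr_Q^{-d-1}\Big)^{1/2}\leq C\lambda^{-d/2}.
\]
Summing over $Q$ with the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eqLow}
|\langle\sigma,\Pi G\rangle|\leq C\lambda^{-3d/4}L^{1-d/2}\cD(G)^{1/2}.
\end{equation}
Finally, $\|\sigma\|^2=\|\sigma-\Pi\sigma\|^2+\langle\sigma,\Pi\sigma\rangle$. With $\mathcal E=L^{d+2}\cD(\sigma)$, the bounds \eqref{eqHigh} and \eqref{eqLow} for $G=\sigma$ yield
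\[
L^d\|\sigma\|^2\leq C\big(\lambda^2\mathcal E+\lambda^{-3d/4}\mathcal E^{1/2}\big)\leq C\big(\lambda^2\mathcal E+\lambda^{-3d/2-2}\big).\qedhere
\]
\end{proof}

\section{Asymptotic results}\label{SectAsymptotics}
We have $\E X_t=vt$ for all $t$, see Appendix~\ref{AppMean}. We denote the covariance matrix of $X_t$ by
\[
V(t)=\E[\bar X_t\otimes\bar X_t]=\chi^{-1}\sum_x(x-vt)\otimes(x-vt)\Cov(\eta_t(x),\eta_0(0)).
\]

\subsection{Large time results}
\begin{thm}\label{thmMain}
Let $d\geq3$, $\rho\in(0,1)$, and let $p$ be a finite range kernel whose support generates $\Z^d$. There are a positive definite matrix $D$ and $c>0$ such that $V(t)=tD+O(t^{1-c})$ as $t\to\infty$. For $\nu_\rho$-almost every $\eta$, the law under $\Pb_\eta$ of
\begin{equation}
\Big(\frac{X_{Nt}-vNt}{\sqrt N}\Big)_{t\geq0}
\end{equation}
converges as $N\to\infty$, in the Skorokhod topology, to the law of the centered Brownian motion with covariance matrix $D$. In particular, the same convergence holds under $\Pb$.
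\end{thm}

By its definition through $V(t)$, the matrix $D/2$ is the bulk diffusion matrix of the gas. The second theorem concerns the two-point function and the return to equilibrium.

\begin{thm}\label{thmTwoPoint}
Under the same assumptions the following holds.
\begin{itemize}
\item[(a)] For all $t,r\geq0$,
\begin{equation}\label{eqTail}
\Pb(|X_t-vt|\geq r)\leq C\exp\Big(-\frac{c\,r^2}{1+t+r}\Big).
\end{equation}
\item[(b)] For every local function $G$ and all $t\geq1$, $\|P_tG-\nu(G)\|^2\leq C_G\,t^{-d/2}$.
\item[(c)] As $t\to\infty$, uniformly in $x\in\Z^d$,
\begin{equation}
\Pb(X_t=x)=\frac{\exp\big(-\frac1{2t}(x-vt)\cdot D^{-1}(x-vt)\big)}{(2\pi t)^{d/2}\sqrt{\det D}}+o(t^{-d/2}).
\end{equation}
\end{itemize}
\end{thm}

Besides Theorem~\ref{thmSmooth}, the proofs have two ingredients: localization of the particle, and the smallness of the nonlinear part of $P_tY(\varphi)$. Both follow from one weighted energy estimate, which we derive first. We then show that the increments of $X$ have almost deterministic conditional means and covariances, and conclude by the martingale central limit theorem.

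\begin{remark}
The assumption $d\geq3$ enters only through Hardy's inequality \eqref{eqHardyZ}. For $m\neq0$ it is natural, since the particle is superdiffusive in lower dimensions~\cite{BS10,Ya04}. We do not treat the limit process in $d=2$, nor initial data with a shock in $d\geq2$.
\end{remark}

\subsection{Weighted energy estimates}
Let $\cU=\{\pm e_1,\ldots,\pm e_d\}$. For $u\in\cU$ and a finite non-empty set $A$ we define
\begin{equation}
\begin{aligned}
M_u(A)&=\max_{x\in A}u\cdot x,&\qquad H_u(A)&=\{y\in\Z^d: u\cdot y>M_u(A)\},\\
\wid(A)&=\sum_{u\in\cU}M_u(A),& k_u(A)&=\#\{x\in A:u\cdot x\geq M_u(A)-2R\}-1 .
\end{aligned}
\end{equation}
Thus $\wid(A)$ is the sum of the side lengths of the smallest box containing $A$. The condition $k_u(A)=0$ says that one point of $A$ is ahead of all the others by more than $2R$ in direction $u$. In this subsection all functions have mean zero, and all sums run over non-empty sets.

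\begin{prop}\label{propWeights}
There are $\alpha_0,\alpha_1\in(0,1]$ with the following property. Let $\varphi$ have finite support, and let $f_t$ be the coefficients of $P_tY(\varphi)$. For $u\in\cU$ and $0<\theta\leq\alpha_0$,
\begin{equation}\label{eqDavies}
\sum_Ae^{2\theta M_u(A)}f_t(A)^2\leq e^{2(C\theta^2-\theta u\cdot v)t}\sum_ye^{2\theta u\cdot y}\varphi(y)^2 .
\end{equation}
Moreover,
\begin{equation}\label{eqPower}
\sup_{t\geq0}\sum_A(1+\wid(A))^{2\alpha_1}f_t(A)^2+\int_0^\infty\sum_{|A|\geq2}(1+\wid(A))^{2\alpha_1-2}f_t(A)^2\,dt\leq C\|\varphi\|_2^2 .
\end{equation}
\end{prop}

We treat the two estimates together. Let $\alpha\in(0,1]$, and choose a set of directions $U$, functions $\vartheta,\gamma$, and a family of sets $\mathfrak A$ in one of the following two ways:
\begin{itemize}
\item[(I)] $U=\{u\}$, $\vartheta\in(0,1]$ is constant, $\gamma(n)=\alpha\vartheta n$, and $\mathfrak A$ consists of all non-empty sets;
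\item[(II)] $U=\cU$, $\vartheta(n)=1/(1+n)$, $\gamma(n)=\alpha\log\max\{1,n/(dR)\}$, and $\mathfrak A$ consists of the sets with at least two points.
\end{itemize}
Put
\[
W(A)=\sum_{u\in U}M_u(A),\quad \Phi(A)=\gamma(W(A)),\quad \vartheta(A)=\vartheta(W(A)),\quad k(A)=\sum_{u\in U}k_u(A).
\]
If a point of $A$ is displaced by a bounded distance, or a new point is added at bounded distance from $A$, then $W$ changes from $n$ to $n+j$ with $j$ bounded. With $\gamma'(n)=\gamma(n+1)-\gamma(n)$, in both cases
\begin{equation}\label{eqTaylor}
\begin{aligned}
|\vartheta(n+j)-\vartheta(n)|&\leq C\vartheta(n)^2,&\quad |\gamma(n+j)-\gamma(n)|&\leq C\alpha\vartheta(n),\\
\vartheta(n+j)&\leq C\vartheta(n),& |\gamma(n+j)-\gamma(n)-j\gamma'(n)|&\leq C\alpha\vartheta(n)^2 .
\end{aligned}
\end{equation}
Here and below, constants do not depend on $\alpha$ or on the constant $\vartheta$ of case (I). All errors will be compared with
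\[
\cB(g)=\cD(g)+\sum_{A\in\mathfrak A}\vartheta(A)^2g(A)^2 .
\]

The next lemma uses the fact that an extreme point of a set has an empty half-space in front of it.

\begin{lem}\label{lemExtreme}
Let $g$ have finite support and let $u\in\cU$. For any choice of points $z(B)\in\Z^d$,
\begin{equation}\label{eqH1}
\sum_B\sum_{y\in H_u(B)}\frac{g(B\cup\{y\})^2}{(1+|y-z(B)|)^2}\leq C\cD(g).
\end{equation}
Furthermore,
\begin{equation}\label{eqH2}
\sum_{|A|\geq2}\frac{g(A)^2}{(1+\wid(A))^2}\leq C\cD(g),
\end{equation}
\begin{equation}\label{eqTies}
\sum_A\vartheta(A)k_u(A)g(A)^2\leq C\cB(g).
\end{equation}
\end{lem}
\begin{proof}
For fixed $B$, extend $y\mapsto g(B\cup\{y\})$ from the half-space $H_u(B)$ to $\Z^d$ by even reflection, and apply \eqref{eqHardyZ}. The resulting energies, summed over $B$, are at most $C\cD(g)$ by \eqref{eqPath}. This is \eqref{eqH1}.

For $|A|\geq2$ pick $x\in A$ with $u\cdot x=M_u(A)$. Put $B=A\setminus\{x\}$, $y=x+u$ and $A^\uparrow=B\cup\{y\}$. The map $A\mapsto A^\uparrow$ is injective, because $y$ is the unique extreme point of $A^\uparrow$ in direction $u$. By \eqref{eqPath}, $\sum_A(g(A)-g(A^\uparrow))^2\leq C\cD(g)$. If $z(B)\in B$, then $|y-z(B)|\leq1+\wid(A)$. So \eqref{eqH2} follows from \eqref{eqH1}.

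For \eqref{eqTies}, let $k_u(A)\geq1$, and let $x$ be any of the $k_u(A)+1$ points of $A$ with $u\cdot x\geq M_u(A)-2R$. With $B=A\setminus\{x\}$ we have $|u\cdot x-M_u(B)|\leq2R$. Let $y$ be the point of $x+\Z u$ with $u\cdot y=M_u(B)+1$. Then $|y-x|\leq2R+1$ and
\[
\vartheta(A)g(A)^2\leq2\big(g(A)-g(B\cup\{y\})\big)^2+C\vartheta(B\cup\{y\})\,g(B\cup\{y\})^2 .
\]
Sum over the pairs $(A,x)$. The first term contributes at most $C\cD(g)$, by \eqref{eqPath}. In the second term each pair $(B,y)$ occurs at most $4R+1$ times. With $A_j=B\cup\{y+ju\}$, a telescoping sum and \eqref{eqTaylor} give
\[
\vartheta(A_0)g(A_0)^2\leq C\sum_{j\geq0}\Big[\big(g(A_{j+1})-g(A_j)\big)^2+\vartheta(A_j)^2g(A_j)^2\Big].
\]
The set $A_j$ has at least two points, and it determines $B$, $y$ and $j$. Hence the sum of the right hand side over $(B,y)$ is at most $C\cB(g)$.
\end{proof}

We let $e^{\pm\Phi}$ act by multiplication on coefficients.

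\begin{lem}\label{lemForm}
Let $\bar u=\sum_{u\in U}u$. There is $C_0\geq1$ such that, for $g$ with finite support,
\begin{equation}
\langle e^\Phi g,\cL e^{-\Phi}g\rangle\leq-\cD(g)-(v\cdot\bar u)\sum_A\gamma'(W(A))g(A)^2+C_0\alpha\,\cB(g).
\end{equation}
\end{lem}
\begin{proof}
The part of \eqref{eqGen} which contains $\pa$ is the sum over unordered pairs of $\pa(y-x)(\eta(x)-\eta(y))(T_{xy}-1)$. Using $\psi_x^2=1+(1-2\rho)\psi_x/\sqrt\chi$, we find
\[
(\eta(x)-\eta(y))(T_{xy}-1)\psi_x=2\sqrt\chi\,(\psi_x\psi_y-1)-(1-2\rho)(\psi_x+\psi_y).
\]
Since $\sum_z\pa(z)=0$ and $\sum_{x,y\in A}\pa(y-x)=0$, it follows that
\begin{equation}
\begin{aligned}
\cL\Psi_A={}&\sum_{x\in A,\,y\notin A}\Big[\ps(y-x)(\Psi_{A^{xy}}-\Psi_A)-(1-2\rho)\,\pa(y-x)\Psi_{A^{xy}}\Big]\\
&+2\sqrt\chi\sum_{x\in A,\,y\notin A}\pa(y-x)\Psi_{A\cup\{y\}}+2\sqrt\chi\sum_{x,y\in A}\pa(y-x)\Psi_{A\setminus\{x\}} .
\end{aligned}
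\end{equation}
Call $(A,x,y)$ a \emph{move} if $x\in A$, $y\notin A$ and $|y-x|\leq R$. For a move write $A'=A^{xy}$ and $A^+=A\cup\{y\}$. Pairing each transition with its reverse, we get
\[
\langle e^\Phi g,\cL e^{-\Phi}g\rangle=-\cD(g)+I_1-(1-2\rho)I_2+4\sqrt\chi\,I_3,
\]
where, with sums over all moves,
\begin{align*}
I_1&=\sum\ps(y-x)\,g(A)g(A')\big(\cosh(\Phi(A')-\Phi(A))-1\big),\\
I_2&=\sum\pa(y-x)\,g(A)g(A')\sinh(\Phi(A')-\Phi(A)),\\
I_3&=\sum\pa(y-x)\,g(A)g(A^+)\sinh(\Phi(A^+)-\Phi(A)).
\end{align*}
Only sets $A\in\mathfrak A$ contribute. Indeed, in case (II) a singleton $A$ has $\Phi(A)=\Phi(A')=\Phi(A^+)=0$. A move can change $M_u$ only if $u\cdot x\geq M_u(A)-R$. So for given $A$, at most $C(1+k(A))$ moves have $W(A')\neq W(A)$. By \eqref{eqTies} and $\vartheta\leq1$,
\begin{equation}\label{eqBoth}
\sum_{A\in\mathfrak A}\big(\vartheta(A)^2+\vartheta(A)k(A)\big)g(A)^2\leq C\cB(g).
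\end{equation}

\emph{The term $I_1$.} By symmetry in $A$ and $A'$, \eqref{eqTaylor} and \eqref{eqBoth},
\[
|I_1|\leq C\alpha^2\sum_{A\in\mathfrak A}\vartheta(A)^2(1+k(A))g(A)^2\leq C\alpha\cB(g).
\]

\emph{The term $I_2$.} Write $g(A')=g(A)+(g(A')-g(A))$. The second summand contributes at most $C\alpha\cB(g)$, by
\[
\vartheta(A)|g(A)||g(A')-g(A)|\leq\vartheta(A)^2g(A)^2+(g(A')-g(A))^2
\]
and \eqref{eqBoth}. For the first summand, \eqref{eqTaylor} gives for $A\in\mathfrak A$
\begin{align*}
\sum_{x,y}\pa(y-x)\sinh(\Phi(A')-\Phi(A))={}&\gamma'(W(A))\sum_{u\in U}\sum_{x,y}\pa(y-x)\big(M_u(A')-M_u(A)\big)\\
&+O\big(\alpha\vartheta(A)^2(1+k(A))\big).
\end{align*}
Suppose that $k_u(A)=0$. Then only the extreme point can change $M_u$, none of its moves is blocked, and it remains extreme after each of them. So the inner sum equals $\sum_z\pa(z)\,u\cdot z=u\cdot m$. In general the inner sum is therefore $u\cdot m+O(k_u(A))$. By \eqref{eqBoth},
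\[
I_2=(m\cdot\bar u)\sum_A\gamma'(W(A))g(A)^2+O(\alpha\cB(g)).
\]
In case (II) we have $\bar u=0$, so including the singletons in this sum changes nothing.

\emph{The term $I_3$.} A move contributes only if $y\in H_u(A)$ for some $u\in U$, and then its contribution is at most $C\alpha\vartheta(A)|g(A)g(A^+)|$. Fix $u$.

If $k_u(A)=0$, then $x$ is the extreme point of $A$, which we take as $z(A)$, and $y$ has boundedly many values. We use $\vartheta(A)|g(A)g(A^+)|\leq\vartheta(A)^2g(A)^2+g(A^+)^2$. The sum of the last term is at most $C\cD(g)$ by \eqref{eqH1}.

If $k_u(A)\geq1$, we use $\vartheta(A)|g(A)g(A^+)|\leq\vartheta(A)g(A)^2+C\vartheta(A^+)g(A^+)^2$. A given $A$ occurs in at most $Ck_u(A)$ such moves. A given $A^+$ determines $y$ as its unique extreme point, so it occurs in boundedly many moves, and $k_u(A^+)\geq1$ because $|x-y|\leq R$. Both terms are thus controlled by \eqref{eqTies}. Altogether $|I_3|\leq C\alpha\cB(g)$.
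\end{proof}

\begin{proof}[Proof of Proposition~\ref{propWeights}]
Let $\cL_\Lambda$ be the finite rank approximation of Appendix~\ref{AppInput}, with $\Lambda$ containing the support of $\varphi$. Put $g_t=e^\Phi e^{t\cL_\Lambda}Y(\varphi)$. It has finite support and mean zero, and
\[
\tfrac12\tfrac{d}{dt}\|g_t\|^2=\langle e^\Phi g_t,\cL e^{-\Phi}g_t\rangle .
\]
In case (I) take $\alpha=\alpha_0=1/C_0$ and $\vartheta=\theta/\alpha_0$. By Lemma~\ref{lemForm}, the right hand side is at most $(C\theta^2-\theta u\cdot v)\|g_t\|^2$.

In case (II) we have $\bar u=0$, and $\cB\leq C\cD$ by \eqref{eqH2}. For a small enough $\alpha=\alpha_1$, the right hand side is at most
\[
-\tfrac12\cD(g_t)\leq-c\sum_{|A|\geq2}(1+\wid(A))^{-2}g_t(A)^2 .
\]
In this case $e^{\Phi(A)}$ is comparable to $(1+\wid(A))^{\alpha_1}$. Integrate in time and let $\Lambda\uparrow\Z^d$. All coefficients converge, so Fatou's lemma gives \eqref{eqDavies} and \eqref{eqPower}.
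\end{proof}

\subsection{Localization}
For $h,L\geq1$ let
\[
O(h,L)=\max_{|x|\leq L}\sup_{t\leq h}|\bar X^x_t-x| .
\]

\begin{prop}\label{propLoc}
The bound \eqref{eqTail} holds. Moreover, for $h\geq3$, $L\leq h^2$ and $\lambda\geq1$,
\begin{equation}\label{eqOsc}
\Pb\big(O(h,L)>\lambda\sqrt h\log h\big)\leq Ch^Ce^{-c\lambda\log^2h}.
\end{equation}
In particular $\E\,O(h,L)^j\leq C_j(\sqrt h\log h)^j$ for every $j\geq1$.
\end{prop}
\begin{proof}
For $t\leq1$, \eqref{eqTail} follows from the bound on the jump rate. Let $t\geq1$, $\ell=\lceil\sqrt t\rceil$, $z\in\Z^d$, and let $\varphi$ be the indicator of $\{|y|\leq2\ell\}$. If $|x+z|\leq\ell$, then \eqref{eqLinear} gives $f_t(\{x\})\geq\Pb(|X_t-z|\leq\ell)$. Keep only these singletons in \eqref{eqDavies}. We obtain
\[
\Pb(|X_t-z|\leq\ell)\leq C\exp\big(\theta u\cdot(z-vt)+3\theta\ell+C\theta^2t\big).
\]
Let $s=|z-vt|$ and choose $u$ with $u\cdot(z-vt)=-s$. Use $3\theta\ell\leq3+3\theta^2t$ and take $\theta=\min\{\alpha_0,cs/t\}$ with $c$ small. The right hand side is then at most $C\exp(-c\min\{s^2/t,s\})$. For $r\geq2\ell$, sum this over $z\in\ell\Z^d$ with $s\geq r/2$. Since $\min\{s^2/t,s\}\geq s/\ell$ for such $z$, half of the exponent suffices to bound the sum by a constant. This proves \eqref{eqTail}, which is trivial for $r<2\ell$.

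For \eqref{eqOsc}, apply \eqref{eqTail} with $r=\frac12\lambda\sqrt h\log h$ to all starting points $|x|\leq L$ and all integer times up to $h$. In each unit time interval the number of jumps of $X^x$ is dominated by a Poisson variable of mean $2$. A union bound concludes the proof.
\end{proof}

We can now verify the hypothesis of Theorem~\ref{thmSmooth} in the two situations that we need.

\begin{cor}\label{corSmooth}
Let $G\in L^2$. For $t\geq1$,
\begin{equation}\label{eqOneSite}
\E|\partial_0P_tG(\eta_0)|\leq Ct^{-d/4}\|G\| .
\end{equation}
For $\tau\geq3$ and $\sqrt\tau\log\tau\leq L\leq\tau^2$,
\begin{equation}\label{eqAllSites}
\E\max_{|x|\leq L}|\partial_xP_\tau G(\eta_0)|\leq CL^{-d/2}(L^2/\tau)^{(d+1)/2}\|G\| .
\end{equation}
\end{cor}
\begin{proof}
For \eqref{eqOneSite} take $Z=0$, $\tau=t$ and $L=\sqrt t$; then \eqref{eqMoment} follows from \eqref{eqTail}. For \eqref{eqAllSites} let $Z$ be a site where the maximum is attained; then $|\bar X^Z_t|\leq L+O(\tau,L)$ for $t\leq\tau$, and \eqref{eqMoment} follows from Proposition~\ref{propLoc}. In both cases let $w$ be the sign of $\partial_ZP_\tau G(\eta_0)$.
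\end{proof}

For $x\in A$ we have $\langle\Psi_A,P_tG\rangle=\langle\Psi_{A\setminus\{x\}},\partial_xP_tG\rangle$. So \eqref{eqOneSite} and translation invariance bound $\|P_t^*\Psi_A\|$. The same applies to the kernel $p(-\,\cdot)$. Hence, for non-empty $A$ and $t\geq1$,
\begin{equation}\label{eqDecay}
\|P_t\Psi_A\|+\|P_t^*\Psi_A\|\leq C_At^{-d/4}.
\end{equation}
Since $q_t(x)=\langle P^*_{t/2}\psi_0,P_{t/2}\psi_x\rangle$, we also get
\begin{equation}\label{eqDiag}
\sup_xq_t(x)\leq Ct^{-d/2}.
\end{equation}

\subsection{Decay of the nonlinear part}
\begin{prop}\label{propLin}
Let $\beta=\alpha_1/(1+\alpha_1)$. For every $\varphi$ with finite support and every interval $I\subset[0,\infty)$ of length $\tau\geq1$,
\begin{equation}
\frac1\tau\int_I\big\|(P_sY(\varphi))^{\geq2}\big\|^2ds\leq C\tau^{-\beta}\|\varphi\|_2^2 .
\end{equation}
\end{prop}
\begin{proof}
For $r\geq1$ and any $A$ we have
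\[
1\leq r^{-2\alpha_1}(1+\wid(A))^{2\alpha_1}+r^2(1+\wid(A))^{2\alpha_1-2}.
\]
By \eqref{eqPower}, the average is at most $C(r^{-2\alpha_1}+r^2/\tau)\|\varphi\|_2^2$. Take $r=\tau^{1/(2+2\alpha_1)}$.
\end{proof}

We combine this with \eqref{eqAllSites} to control the first two moments of the displacement, simultaneously for all starting points in a box somewhat larger than the diffusive scale. Define
\[
b_t(x,\eta)=\E_\eta[\bar X^x_t-x],\qquad \Gamma_t(x,\eta)=\E_\eta\big[(\bar X^x_t-x)\otimes(\bar X^x_t-x)\big],
\]
and fix $\delta=\beta/(3d+10)$ and $\kappa=\delta/3$.

\begin{prop}\label{propMoments}
For $h$ large enough and $L=h^{1/2+\delta}$,
\begin{equation}
\E\max_{|x|\leq L}|b_h(x,\eta_0)|\leq Ch^{1/2-\kappa},\qquad \E\max_{|x|\leq L}|\Gamma_h(x,\eta_0)-V(h)|\leq Ch^{1-\kappa}.
\end{equation}
\end{prop}
\begin{proof}
Put $\tau=h^{1-\delta}$. By the choice of $\delta$,
\begin{equation}\label{eqGain}
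(L^2/\tau)^{(d+1)/2}\tau^{-\beta/2}\leq h^{-3\delta}.
\end{equation}
Let $\pi$ be a monomial on $\R^d$ of degree $j\in\{1,2\}$, and let $\varphi(y)=\pi(y-vh)\Id_{|y-vh|\leq3L}$. Then $\|\varphi\|_2\leq CL^{j+d/2}$. By Proposition~\ref{propLin} there is $r\in[\tau,2\tau]$, the same for the finitely many $\pi$, such that with $s=h-r$ the function $G=(P_sY(\varphi))^{\geq2}$ satisfies
\[
\|G\|\leq C\tau^{-\beta/2}L^{j+d/2}.
\]
By \eqref{eqLinear} we have $P_sY(\varphi)=Y(\varphi_s)+G$, with $\varphi_s(x)=\E\varphi(x+X_s)$. Apply $\partial_xP_r$ to this identity. Using \eqref{eqLinear} again, we get for $\nu$-almost every $\eta$
\[
\E_\eta\varphi(X^x_h)=\E_\eta\varphi_s(X^x_r)+\partial_xP_rG(\eta).
\]
By \eqref{eqAllSites} and \eqref{eqGain}, the maximum over $|x|\leq L$ of the modulus of the last term has expectation at most $CL^jh^{-3\delta}$.

Next we remove the cutoff. Let $\tilde\pi(y)=\E\pi(y+\bar X_s)$. On the event $\{O(h,L)\leq L\}$ we have $\varphi(X^x_h)=\pi(\bar X^x_h)$ for all $|x|\leq L$. On this event also $|\bar X^x_r|\leq2L$, so \eqref{eqTail} gives $\varphi_s(X^x_r)=\tilde\pi(\bar X^x_r)+O(h^{-10})$. By \eqref{eqOsc}, the complementary event contributes $O(h^{-10})$ to the expectation. Hence
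\begin{equation}\label{eqMonomial}
\E\max_{|x|\leq L}\big|\E_{\eta_0}\pi(\bar X^x_h)-\E_{\eta_0}\tilde\pi(\bar X^x_r)\big|\leq CL^jh^{-3\delta}.
\end{equation}
Since $\E\bar X_s=0$, we have $\tilde\pi=\pi$ for $j=1$, and $\tilde\pi=\pi+V_{il}(s)$ for $\pi(y)=y_iy_l$. Expand $(y-x)\otimes(y-x)$ in monomials in $y$ and use $|x|\leq L$. Then \eqref{eqMonomial} gives
\[
\E\max_{|x|\leq L}|b_h-b_r|\leq Ch^{1/2-2\delta},\qquad \E\max_{|x|\leq L}|\Gamma_h-\Gamma_r-V(s)|\leq Ch^{1-\delta}.
\]
By Proposition~\ref{propLoc}, $\E\max|b_r|\leq C\sqrt\tau\log h$ and $\E\max|\Gamma_r|\leq C\tau\log^2h$. This proves the claim with $V(s)$ in place of $V(h)$. Finally $V(h)=\E\Gamma_h(0,\eta_0)$, so $|V(h)-V(s)|\leq Ch^{1-\kappa}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmMain}}
For large $h$ and integers $k\geq0$ we set
\[
\xi_k=\bar X_{(k+1)h}-\bar X_{kh},\qquad o_k=\sup_{t\leq h}|\bar X_{kh+t}-\bar X_{kh}|,
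\]
\[
b^{(k)}=b_h(X_{kh},\eta_{kh}),\qquad \Gamma^{(k)}=\Gamma_h(X_{kh},\eta_{kh}).
\]
By the Markov property, $b^{(k)}$ and $\Gamma^{(k)}$ are the conditional expectations of $\xi_k$ and $\xi_k\otimes\xi_k$ given the history up to time $kh$. This holds under $\Pb$ and under each $\Pb_\eta$.

Let $k\leq h^\delta$ and $L=h^{1/2+\delta}$. By \eqref{eqTail}, the site $X_{kh}$ lies in the box of radius $L$ around a lattice point nearest to $vkh$, except on an event of probability at most $C\exp(-ch^\delta)$. This box is deterministic and $\eta_{kh}$ has law $\nu$. So we may bound $b^{(k)}$, $\Gamma^{(k)}-V(h)$ and $o_k$ by the maxima in Propositions~\ref{propMoments} and~\ref{propLoc}, whatever the dependence between $X_{kh}$ and $\eta_{kh}$. On the exceptional event we use the bound on the jump rate. For $k\leq h^\delta$ we obtain
\begin{equation}\label{eqSteps}
\E|b^{(k)}|\leq Ch^{1/2-\kappa},\qquad \E|\Gamma^{(k)}-V(h)|\leq Ch^{1-\kappa},\qquad \E o_k^4\leq Ch^2\log^4h .
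\end{equation}

\emph{The covariance matrix.} We have
\[
V((k+1)h)=V(kh)+\E\Gamma^{(k)}+\E\big[\bar X_{kh}\otimes b^{(k)}+b^{(k)}\otimes\bar X_{kh}\big].
\]
For $k=1,2$, split the last expectation according to whether $|\bar X_{kh}|\leq\sqrt h\log h$. By \eqref{eqSteps}, \eqref{eqTail} and $|b^{(k)}|\leq Ch$, it is $O(h^{1-\kappa}\log h)$. Therefore
\begin{equation}\label{eqCauchy}
\Big|\frac{V(nh)}{nh}-\frac{V(h)}h\Big|\leq Ch^{-\kappa/2},\qquad n=2,3.
\end{equation}
It follows that $D(h)=\lim_{j\to\infty}V(2^jh)/(2^jh)$ exists, locally uniformly in $h>0$. This function is continuous, and \eqref{eqCauchy} gives $D(2h)=D(3h)=D(h)$. As $\log2/\log3$ is irrational, it equals a constant $D$. Summing \eqref{eqCauchy} over dyadic scales, we get
\begin{equation}\label{eqD}
|V(h)-hD|\leq Ch^{1-\kappa/2}.
\end{equation}

\emph{Convergence of the process.} It is enough to consider $t\in[0,1]$, since other time intervals are reached by changing $N$. For large $N$ put $n=\lfloor N^{\kappa/2}\rfloor$ and $h=N/n$. Then $n\leq h^\kappa$. Define
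\[
\Delta_N=\sum_{k<n}\Big(N^{-1/2}|b^{(k)}|+N^{-1}|\Gamma^{(k)}-hD|+N^{-2}o_k^4\Big).
\]
By \eqref{eqSteps} and \eqref{eqD},
\[
\E\Delta_N\leq C\big(\sqrt n\,h^{-\kappa}+h^{-\kappa/2}+n^{-1}\log^4h\big)\leq CN^{-c}.
\]
Let $N_j=j^K$ with $Kc>1$. Then $\sum_j\E\Delta_{N_j}<\infty$, so $\E_\eta\Delta_{N_j}\to0$ for $\nu$-almost every $\eta$. Fix such an $\eta$, and let $N\to\infty$ along $(N_j)$.

Under $\Pb_\eta$, the variables $\zeta_k=(\xi_k-b^{(k)})/\sqrt N$ are martingale differences. Their conditional covariances are $(\Gamma^{(k)}-b^{(k)}\otimes b^{(k)})/N$. The sum of these over $k<\lfloor nt\rfloor$ differs from $\lfloor nt\rfloor D/n$ by at most $C(\Delta_N+\Delta_N^2)$. Also $\sum_{k<n}\E_\eta|\zeta_k|^4\leq C\E_\eta\Delta_N$. By the martingale central limit theorem, the process $\sum_{k<\lfloor nt\rfloor}\zeta_k$ converges to the Brownian motion with covariance matrix $D$. Since
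\[
\sup_{t\leq1}\Big|\frac{\bar X_{Nt}}{\sqrt N}-\sum_{k<\lfloor nt\rfloor}\zeta_k\Big|\leq\Delta_N+\Delta_N^{1/4},
\]
so does $\bar X_{Nt}/\sqrt N$. For $N_{j-1}\leq N\leq N_j$, the process at scale $N$ is obtained from the one at scale $N_j$ by rescaling space and time by factors which tend to $1$. The limit has continuous paths, so the convergence holds as $N\to\infty$ without restriction.

Finally, by \eqref{eqDiag} the limit law of $\bar X_t/\sqrt t$ under $\Pb$ has a bounded density. Hence $D$ is positive definite.\qed

\subsection{Proof of Theorem~\ref{thmTwoPoint}}
Part (a) is contained in Proposition~\ref{propLoc}. Part (b) follows from \eqref{eqDecay}, because $G-\nu(G)$ is a finite linear combination of the $\Psi_A$ with $A\neq\emptyset$. For (c) we need to compare translations with the Dirichlet form. Let $\Theta_z$ be the isometry with $\Theta_z\Psi_A=\Psi_{A+z}$.

\begin{lem}\label{lemShift}
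For $G\in L^2$, $z\in\Z^d$ and $n\geq1$,
\begin{equation}
\|\Theta_zG-G\|^2\leq Cn|z|^2\cD(G)+\frac4n\sum_x\|\partial_xG\|^2 .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eqDeriv}, the part of $G$ on sets with more than $n$ points has squared norm at most $n^{-1}\sum_x\|\partial_xG\|^2$. So we may assume that $G$ is supported on sets with at most $n$ points. By the triangle inequality we may also assume $z=u\in\cU$.

Order $\Z^d$ by decreasing value of $u\cdot x$, with ties broken lexicographically, and list the points of $A$ as $x_1,x_2,\ldots$ in this order. Let $A_j$ be obtained from $A$ by shifting $x_1,\ldots,x_j$ by $u$. The step from $A_{j-1}$ to $A_j$ moves $x_j$ to an empty neighbor. The pair $(A_{j-1},x_j)$ determines $j$, as the rank of $x_j$ in $A_{j-1}$, and thus also $A$. By \eqref{eqPath},
\[
\sum_A(g(A+u)-g(A))^2\leq n\sum_A\sum_{j\leq|A|}(g(A_j)-g(A_{j-1}))^2\leq Cn\cD(G).\qedhere
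\]
\end{proof}

Let $t$ be large, $\e=\beta/(2d)$ and $\ell=\lceil t^{1/2-\e}\rceil$. Put $F_s=P_s\psi_0$, and let $\bar F_s$ be the average of $\Theta_zF_s$ over $z\in\{1,\ldots,\ell\}^d$. Then $\bar F_s=P_sY(\varphi)$ with $\|\varphi\|_2^2=\ell^{-d}$. By \eqref{eqEnergy}, \eqref{eqDecay} and Proposition~\ref{propLin}, there is $s\in[t/4,t/2]$ with
\begin{equation}\label{eqGoodTime}
\cD(F_s)\leq Ct^{-d/2-1},\qquad \|\bar F_s^{\geq2}\|^2\leq Ct^{-d/2-\beta/2}.
\end{equation}
By \eqref{eqLinear}, $\partial_xF_s(\eta)=\Pb_\eta(X^x_s=0)$, so $\|\partial_xF_s\|^2\leq q_s(-x)$. Use this bound and \eqref{eqTail} for $|x+vs|>\sqrt t\log t$, and Lemma~\ref{lemHardy} for the other $x$. This gives
\[
\sum_x\|\partial_xF_s\|^2\leq Ct^{-d/2}\log^2t .
\]
Lemma~\ref{lemShift} with $n=\lceil t^\e\rceil$ now yields $\|F_s-\bar F_s\|^2\leq Ct^{-d/2-\e}\log^2t$. Together with \eqref{eqGoodTime}, this shows that $\|F_s^{\geq2}\|=o(t^{-d/4})$.

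We have $q_t(x)=\langle P^*_{t-s}\psi_0,\Theta_xF_s\rangle$. The coefficients of these two functions at $\{y\}$ are $q_{t-s}(y)$ and $q_s(x-y)$. By \eqref{eqDecay}, uniformly in $x$,
\[
q_t(x)=\int_{[-\pi,\pi]^d}e^{-\mathrm ik\cdot x}\,\hat q_{t-s}(k)\,\hat q_s(k)\,\frac{dk}{(2\pi)^d}+o(t^{-d/2}),
\]
where $\hat q_s(k)=\E e^{\mathrm ik\cdot X_s}$. By Parseval's identity, \eqref{eqDecay} and \eqref{eqGoodTime},
\[
\int|\hat q_{t-s}(k)|^2dk\leq Ct^{-d/2},\qquad \int|k|^2|\hat q_s(k)|^2dk\leq C\cD(F_s)\leq Ct^{-d/2-1}.
\]
So the region $|k|>K/\sqrt t$ contributes at most $CK^{-1}t^{-d/2}$. By Theorem~\ref{thmMain}, uniformly on $|k|\leq K/\sqrt t$,
\[
\hat q_{t-s}(k)\,\hat q_s(k)=e^{\mathrm itk\cdot v}\big(e^{-tk\cdot Dk/2}+o(1)\big).
\]
Letting first $t\to\infty$ and then $K\to\infty$ proves (c).\qed

\appendix

\section{Known results used as input}\label{AppInput}
\emph{Hardy's inequality}, see~\cite{RS09}. If $d\geq3$ and $f:\Z^d\to\R$ has finite support, then for every $z\in\R^d$
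\begin{equation}\label{eqHardyZ}
\sum_x\frac{f(x)^2}{(1+|x-z|)^2}\leq C_d\sum_{x\sim y}(f(x)-f(y))^2 .
\end{equation}
Applying this to $\max\{|f|-\e,0\}$ extends it to all $f$ which tend to zero at infinity.

\emph{Spectral gap}, see~\cite{Qu92,LY93}. The nearest neighbor symmetric exclusion process in a cube $Q$ of side $\ell$ has spectral gap at least $c\ell^{-2}$, uniformly in the number of particles. After conditioning on this number and on the configuration outside $Q$, this gives
\begin{equation}\label{eqGap}
\|G-\Pi_QG\|^2\leq C_d\,\ell^2\sum_{x,y\in Q,\ x\sim y}\|T_{xy}G-G\|^2 .
\end{equation}

\emph{Approximation of the semigroup.} Local functions are a core for the generator of $P_t$ in $L^2$, see~\cite[Section~IV.4]{Li85}, and they satisfy $\langle G,\cL G\rangle=-\cD(G)$. For a finite box $\Lambda$, let $J_\Lambda$ be the orthogonal projection on the span of the $\Psi_A$ with $A\subset\Lambda$, and put $\cL_\Lambda=J_\Lambda\cL J_\Lambda$. This is a dissipative operator of finite rank. For local $G$ we have $\cL_\Lambda G=\cL G$ once $\Lambda$ is large. By the Trotter--Kato theorem~\cite[Theorem~1.6.1]{EK86}, $e^{t\cL_\Lambda}\to P_t$ strongly as $\Lambda\uparrow\Z^d$. For $e^{t\cL_\Lambda}G$ with $G=J_\Lambda G$, \eqref{eqEnergy} holds with equality. Fatou's lemma then gives \eqref{eqEnergy} for local $G$, and by density for all $G\in L^2$.

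\emph{Martingale central limit theorem}, see~\cite[Section~7.1]{EK86}. For each $j$, let $(\zeta_{j,k})_{0\leq k<n_j}$ be martingale differences in $\R^d$. Assume that $\sum_k\E|\zeta_{j,k}|^4\to0$, and that for every $t\in[0,1]$ the sum over $k<\lfloor n_jt\rfloor$ of their conditional covariance matrices converges in probability to $tD$. Then $(\sum_{k<\lfloor n_jt\rfloor}\zeta_{j,k})_{t\in[0,1]}$ converges in law to the Brownian motion with covariance matrix $D$.

\section{The mean of the second class particle}\label{AppMean}
The identity $\E X_t=vt$ is well known, and we include the short argument. Let $j_y(\eta)=\sum_zzp(z)\eta(y)(1-\eta(y+z))$. By \eqref{eqRates}, the drift of a second class particle at $x$ is $\chi^{-1/2}\sum_y\partial_xj_y$. By \eqref{eqIdentity} and translation invariance,
\[
\frac{d}{dt}\E X_t=\chi^{-1/2}\sum_y\nu(\partial_0P_tj_y)=\chi^{-1/2}\sum_x\nu(\partial_xP_tj_0).
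\]
The series $\sum_x\|\partial_xP_tj_0\|_\infty$ converges, because the jump rate is bounded. So Russo's formula identifies the right hand side with
\[
\frac{d}{d\rho}\nu_\rho(P_tj_0)=\frac{d}{d\rho}\big(m\rho(1-\rho)\big)=v .
\]

\begin{thebibliography}{99}

\bibitem{Li85}
T.~Liggett, Interacting Particle Systems, Springer, New York, 1985.

\bibitem{Re91}
F.~Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\Z^d$, Comm. Math. Phys. 140 (1991) 417--448.

\bibitem{FF94}
P.A.~Ferrari, L.~Fontes, Shock fluctuations in the asymmetric simple exclusion process, Probab. Theory Relat. Fields 99 (1994) 305--319.

\bibitem{FGN19}
P.L.~Ferrari, P.~Ghosal, P.~Nejjar, Limit law of a second class particle in TASEP with non-random initial condition, Ann. Inst. H. Poincar\'e Probab. Statist. 55 (2019) 1203--1225.

\bibitem{FN23}
P.L.~Ferrari, P.~Nejjar, The second class particle process at shocks, arXiv:2309.09570 (2023).

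\bibitem{BS10}
M.~Bal\'azs, T.~Sepp\"al\"ainen, Order of current variance and diffusivity in the asymmetric simple exclusion process, Ann. of Math. 171 (2010) 1237--1265.

\bibitem{RV21}
M.~Rahman, B.~Vir\'ag, Infinite geodesics, competition interfaces and the second class particle in the scaling limit, arXiv:2112.06849 (2021).

\bibitem{LY97}
C.~Landim, H.-T.~Yau, Fluctuation-dissipation equation of asymmetric simple exclusion processes, Probab. Theory Relat. Fields 108 (1997) 321--356.

\bibitem{CLO01}
C.-C.~Chang, C.~Landim, S.~Olla, Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\geq3$, Probab. Theory Relat. Fields 119 (2001) 381--409.

\bibitem{LOV04}
C.~Landim, S.~Olla, S.R.S.~Varadhan, On viscosity and fluctuation-dissipation in exclusion processes, J. Stat. Phys. 115 (2004) 323--363.

\bibitem{Ya04}
H.-T.~Yau, $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process, Ann. of Math. 159 (2004) 377--405.

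\bibitem{Mo26}
Q.~Moulard, Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process, arXiv:2610.18847 (2026).

\bibitem{SVY00}
S.~Sethuraman, S.R.S.~Varadhan, H.-T.~Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, Comm. Pure Appl. Math. 53 (2000) 972--1006.

\bibitem{KV86}
C.~Kipnis, S.R.S.~Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986) 1--19.

\bibitem{Na58}
J.~Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958) 931--954.

\bibitem{BZ99}
L.~Bertini, B.~Zegarlinski, Coercive inequalities for Kawasaki dynamics: the product case, Markov Process. Related Fields 5 (1999) 125--162.

\bibitem{JLQY99}
E.~Janvresse, C.~Landim, J.~Quastel, H.-T.~Yau, Relaxation to equilibrium of conservative dynamics I: zero-range processes, Ann. Probab. 27 (1999) 325--360.

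\bibitem{Da87}
E.B.~Davies, Explicit constants for Gaussian upper bounds on heat kernels, Amer. J. Math. 109 (1987) 319--333.

\bibitem{Wi71}
K.-O.~Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971) 299--308.

\bibitem{HO77}
M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules, Phys. Rev. A 16 (1977) 1782--1785.

\bibitem{RS09}
G.~Rozenblum, M.~Solomyak, On the spectral estimates for the Schr\"odinger operator on $\Z^d$, $d\geq3$, J. Math. Sci. 159 (2009) 241--263.

\bibitem{Qu92}
J.~Quastel, Diffusion of color in the simple exclusion process, Comm. Pure Appl. Math. 45 (1992) 623--679.

\bibitem{LY93}
S.-L.~Lu, H.-T.~Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, Comm. Math. Phys. 156 (1993) 399--433.

\bibitem{EK86}
S.~Ethier, T.~Kurtz, Markov Processes: Characterization and Convergence, Wiley, New York, 1986.

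\end{thebibliography}

\end{document}
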